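\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ee}{\mathbf e}
\newcommand{\bS}{\mathbf S}
\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
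\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{Exceptional local systems from pairs of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple exceptional group $G$ we construct infinitely many local systems of geometric origin with algebraic monodromy group $G$, each with as many moduli as the rank of $G$. Their monodromy matrices are explicit, and they occur in the middle homology of varieties built from two quadrics on a cone of highest weight vectors. For $E_8$ we obtain eight-parameter families with Hodge numbers $(14,64,92,64,14)$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Serre's question on exceptional motivic Galois groups \cite[\S8.8]{Ser} has a geometric form, which asks for local systems of geometric origin with exceptional monodromy. Examples are now known for all five groups. Those for $G_2$, $F_4$, $E_7$ and $E_8$ were found as rigid local systems on the thrice punctured line. The recent $E_6$-examples of Kr\"amer, Litt and Maculan \cite{KLM} are of another kind. They form an infinite series, live on covers of a ten-dimensional moduli space, and come from an explicit family of varieties. Those authors ask for comparable constructions for the other groups. We take up the problem in the following form:

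\begin{question}
Does every simple exceptional group occur, in infinitely many ways, as a monodromy group in an explicit family of varieties with many moduli?
\end{question}

We show that the answer is yes. One formula gives the local systems for all five groups, and most of the paper is spent on finding them in geometry.

\subsection{Main result}

Let $G$ be a simply connected simple complex group of exceptional type and rank $r$, with maximal torus $T$, Weyl group $W$ and highest root $\theta$. Let $T^\circ\subset T$ be the set of regular elements. The fundamental group of $T^\circ/W$ is the affine Artin group $\cA$, with generators $\sigma_0,\dots,\sigma_r$ \cite{vdL}. A pinning of $G$ gives homomorphisms $\varphi_1,\dots,\varphi_r\colon\SL_2\to G$. For $z\in\CC^\times$ let $\varphi_0\colon\SL_2\to G$ be the homomorphism for the root $-\theta$ whose raising operator is $z\,e_{-\theta}$, where $e_{-\theta}$ is a Chevalley vector. The formula
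\begin{equation}\label{eq:rho}
\rho_z(\sigma_i)\;=\;\varphi_i(b),\qquad b=\begin{pmatrix}2&-1\\1&0\end{pmatrix},
\end{equation}
defines a representation $\rho_z\colon\cA\to G$. Let $\VV_z$ be the local system on $T^\circ/W$ given by a nontrivial representation $V$ of $G$ of least dimension.

To describe the varieties, embed $G_2\subset D_4$ and $F_4\subset E_6$ as fixed groups of pinned automorphisms. In these two cases let $V^\sharp=V\oplus\CC$ be the representation of the larger group, and otherwise put $V^\sharp=V$. Let $C\subset V^\sharp\smallsetminus\{0\}$ be the orbit of a highest weight vector under the simply laced group. The contravariant form on $V^\sharp$ gives two quadrics
\[
q(v)=(v,v)\qquad\text{and}\qquad q_t(v)=(v,tv),\qquad t\in T.
\]
In an orthonormal weight basis these are $\sum v_\mu^2$ and $\sum t^\mu v_\mu^2$. Fix an integer $n>0$. For $G\ne E_8$ put
\begin{equation}\label{eq:Z}
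Z_t\;=\;\{(v,\zeta)\in C\times\CC^\times:\ q(v)=1,\ \ q_t(v)=\zeta^n\}.
\end{equation}
For $G=E_8$ let $Z_t$ consist of the points $(v,\xi_1,\eta_1,\xi_2,\eta_2,\xi_3,s,\zeta)\in C\times\CC^4\times(\CC^\times)^3$ with
\begin{equation}\label{eq:Z8}
\begin{gathered}
q(v)=\xi_1^2+\eta_1^2=\xi_2^2+\eta_2^2=1,\qquad \eta_1^2\eta_2^2\,q_t(v)=s^4,\\
\xi_3^2=\zeta^n+\zeta^{-n}-s^2-s^{-2},
\end{gathered}
\end{equation}
such that $s^4$ and $\zeta^{2n}$ differ from $1$ and from $t^\beta$ for every root $\beta$.

\begin{table}[ht]
\centering
\begin{tabular}{@{}lclcl@{}}
\toprule
$G$&$\dim V$&$C$ is the cone over&$d=\dim Z_t$&Hodge numbers\\
\midrule
$G_2$&$7$&a quadric in $\mathbb P^7$&$6$&$(2,3,2)$\\
$F_4$&$26$&the Cayley plane&$16$&$(6,14,6)$\\
$E_6$&$27$&the Cayley plane&$16$&$(6,15,6)$\\
$E_7$&$56$&the Freudenthal variety&$27$&$(7,21,21,7)$\\
$E_8$&$248$&the adjoint variety&$60$&$(14,64,92,64,14)$\\
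\bottomrule
\end{tabular}
\medskip
\caption{The five families.}\label{table}
\end{table}

A local system is \emph{of geometric origin} if over a dense open subset it is a direct summand of the cohomology of a smooth projective family. By resolution of singularities and the theory of weights, this holds for every composition factor of the homology of a family of smooth varieties. As in \cite{KLM}, the \emph{invariant trace field} of a representation is the intersection of the trace fields of its restrictions to subgroups of finite index.

\begin{maintheorem}
Let $z\neq\pm1$ be a root of unity, and let $n$ be even with $z^n=1$.
\begin{enumerate}
\item The image of $\rho_z$ is Zariski dense in $G$.
\item The local system $\VV_z$ is of geometric origin. Over a dense open subset of $T^\circ$ it is a composition factor of the middle homology $H_d(Z_t,\CC)$.
\item It underlies a polarizable complex variation of Hodge structures with the Hodge numbers in Table~\ref{table}, whose period map is generically an immersion.
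\item The invariant trace field of $\Ad\circ\rho_z$ is $\QQ(z+z^{-1})$.
\end{enumerate}
\end{maintheorem}

By (4), infinitely many of the $\VV_z$ remain distinct after arbitrary dominant base changes. By (3), each has $r$ moduli. For $G=E_r$ the base parametrizes, up to finite ambiguity, del Pezzo surfaces of degree $9-r$ with a nodal anticanonical curve \cite{Loo}. In particular the $E_8$-local systems live on a space that is generically finite over the moduli of del Pezzo surfaces of degree one.

We do not construct algebraic cycles cutting out $\VV_z$. These variations are not of Hermitian type, so they do not address the motivicity of exceptional Shimura varieties.

\subsection{Previous work}

The earlier constructions are as follows.
\begin{itemize}
\item[$G_2$:] Dettweiler and Reiter \cite{DR10} used Katz's middle convolution \cite{Katz}.
\item[$E_7,E_8$:] Yun \cite{Yun14} constructed examples, and also one for $G_2$, as Hecke eigenvalues.
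\item[$F_4$:] Guralnick, L\"ubeck and Yu \cite{GLY} found rigid local systems. F\ae rgeman's theorem on rigid $G$-local systems on curves \cite{Fae} gives their geometric origin.
\item[$E_6$:] Individual motives were found in \cite{BCE}, and families in \cite{KLM}. The latter come from characters of sufficiently large order, and have more moduli than our $E_6$-family.
\end{itemize}
For $E_6$, $E_7$ and $E_8$, rigid local systems on curves cannot account for the main theorem. The local conjugacy classes of a Zariski dense rigid local system on $\mathbb P^1$ have total dimension $2\dim G$, and a noncentral class has dimension at least $22$, $34$, $58$ respectively. So there are at most $7$, $7$, $8$ essential singular points. Moving these and the base point gives at most $5$, $5$, $6$ moduli.

Several ingredients have antecedents. The matrix $b$ is the Burau matrix at $-1$, which governs the monodromy of hyperelliptic curves \cite{AC}. The logarithms of the $\rho_z(\sigma_i)$ are extremal elements in the simply laced case, and Draisma and in 't panhuis \cite{DP} showed that generic extremal elements indexed by an affine Dynkin diagram generate the corresponding simple Lie algebra. Related structures appear in affine Toda theory with boundary \cite{BCDR}. The periods of \eqref{eq:Z} include Harish-Chandra's integrals for spherical functions on split groups, so the Hecke algebra at $-1$ is to be expected from \cite{HO}. Grinberg \cite{Gri} obtained it on symmetric spaces by Picard--Lefschetz theory. Yun's wildly ramified sheaves for $m=2$ in \cite{Yun16} look like an additive analogue of $\VV_z$, and our formulas in type $E_8$ resemble the Lawrence--Krammer representations of \cite{CW}.

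\subsection{Ideas of the proof}

The function $\frac1{2\pi i}\log q_t$ on $\{v\in C:q(v)=1\}$ has nondegenerate critical points, indexed up to sign by the extremal weights of the loop module $V^\sharp[z^{\pm1}]$. It has none at infinity. The Artin group acts on the Lefschetz thimbles, and one intersection number together with the braid relations determines this action. When $V^\sharp$ is minuscule the result is the loop module itself.

For $E_8$ the thimbles account for only $240$ of the $248$ dimensions. We create the missing Cartan subalgebra by a middle convolution, after dividing by an involution that exchanges the two quadrics. For this to work, a certain combination of six vanishing cycles must vanish. A Hecke algebra computation measures the failure, and the two circles in \eqref{eq:Z8} cancel it.

The density and the Hodge numbers are read off from the monodromy at a corner of a toric compactification of $T$.

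\section{The thimble technique}

In this section we give criteria for recognizing $\rho_z$ in a module of thimbles.

\subsection{The affine Artin group}\label{sec:artin}

Write $\ee(x)=e^{2\pi ix}$. Let $\Lambda$ be the coroot lattice, $\ft=\Lambda\otimes\CC$ and $\tW=W\ltimes\Lambda$. Affine roots are affine functions on $\ft$, with $\alpha_0=1-\theta$, and their zero sets are the \emph{mirrors}. If $\ft^\circ$ is the complement of the mirrors, then $T^\circ/W=\ft^\circ/\tW$ via $t=\ee(y)$. The generator $\sigma_i$ is the path out of the fundamental alcove along which $\alpha_i$ makes a counterclockwise half turn.

The group $\cA$ contains commuting Bernstein elements $X^\nu$, $\nu\in\Lambda$, which are the loops near a corner at infinity of $T$; see \cite{vdL} and \cite[\S3.2]{Mac}. For dominant $\nu$, the element $X^\nu$ is the product of the $\sigma_i$ along a reduced word for a translation whose inversions have positive linear parts. For $1\le i\le r$ one has
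\begin{equation}\label{eq:bern}
\sigma_iX^\nu=X^\nu\sigma_i\ \text{ if }(\alpha_i,\nu)=0,\qquad
\sigma_i^{-1}X^\nu\sigma_i^{-1}=X^{s_i\nu}\ \text{ if }(\alpha_i,\nu)=1.
\end{equation}
The same holds in the extended Artin group, with $\nu$ in the coweight lattice.

For simply laced $G$, formula \eqref{eq:rho} respects the braid relations because $b\oplus1$ and $1\oplus b$ satisfy the braid relation in $\SL_3$. For $G_2$ and $F_4$ it is the restriction of the representation for $D_4$ or $E_6$ along the inclusion of maximal tori, which sends $\sigma_i$ to the product over an orbit of nodes.

Until Section~\ref{sec:proof}, the group $G$ is one of $D_4,E_6,E_7,E_8$ and $V=V^\sharp$. Let $\lambda$ be the highest weight of $V$, and put
\[
\Pi\;=\;\tW\lambda\;=\;\{\mu+k:\mu\in W\lambda,\ k\in\ZZ\},
\]
a set of affine functions on $\ft$. Inner products refer to linear parts. The stabilizer of $\lambda$ is an affine Weyl group of type $A_3$, $D_5$, $E_6$ or $E_7$. Hence it is generated by reflections, and $\tW$ is transitive on pairs $(p,\alpha)$ of an element of $\Pi$ and an affine root with a given inner product $0$ or $-1$.

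\subsection{Lefschetz systems}

Let $\Pi^+$ be $\Pi$ or, if $G=E_8$, possibly $\Pi\cup\ZZ$.

\begin{definition}
A \emph{Lefschetz system} with singular set $\Pi^+$ is a $\tW$-equivariant local system $E$ on
\[
\{(y,x)\in\ft^\circ\times\CC:\ x\ne p(y)\text{ for all }p\in\Pi^+\}
\]
with an invariant nondegenerate form $\langle\ ,\ \rangle$, symmetric or alternating, that satisfies the following condition. Near a general point of a hyperplane $\{p=p'\}$ which is not a mirror, the local monodromies about the two colliding points satisfy
\begin{equation}\label{eq:nonint}
(T_p-1)(T_{p'}-1)=(T_{p'}-1)(T_p-1)=0.
\end{equation}
\end{definition}

No third point takes part in such a collision, since $W\lambda$ lies on a sphere.

The \emph{thimble module} $N$ of $E$ is the homology $H_1(\CC\smallsetminus\Pi^+(y),\{\operatorname{Im}x\ll0\};E)$ modulo the cycles on small circles around the singular points. For general $y$ in the alcove the points $p(y)$ are real and distinct. Joining them to the lower half plane by vertical rays gives
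\[
N=\bigoplus_{p\in\Pi^+}N_p,\qquad N_p=\im(T_p-1),
\]
and the boundary map $\partial\colon N\to E$ is the sum of the inclusions. Moving a ray across a point $p'$ changes a class by $\pm(T_{p'}^{\pm1}-1)$ of its boundary, placed in $N_{p'}$. So by \eqref{eq:nonint}, $N$ extends to an equivariant local system on $\ft^\circ$, that is, to an $\cA$-module. Its decomposition is constant on the alcove.

Each $N_p$ carries the nondegenerate form $((T_p-1)v,n)=\langle v,n\rangle$. When $N_p$ is a line, $\delta_p$ denotes a generator of $\partial N_p$.

Let $p_1<\dots<p_m$ be a maximal set of elements of $\Pi^+$ that agree on the wall $\alpha_i=0$. Such a \emph{cluster} is a singleton, a pair $\{p,s_ip\}$, or a triple $\{k-\alpha_i,k,k+\alpha_i\}$. Along $\sigma_i$ it makes a half turn in which the smaller points pass underneath. Straightening the rays gives the following rule.

\begin{itemize}
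\item[(R)] For $n\in N_{p_j}$, the vector $\sigma_in$ is the sum of a leading term $\bar\sigma_in\in N_{s_ip_j}$ and of terms in the $N_{p_l}$ with $p_l>s_ip_j$. The map $\bar\sigma_i$ is parallel transport, hence an isometry. If $p_l$ is the successor of $s_ip_j$, the term in $N_{p_l}$ is $\pm(T_{p_l}^{\pm1}-1)\partial\bar\sigma_in$.
\end{itemize}

The action on a cluster is a local invariant at a general point of the complex mirror, and these points form a connected set. So its isomorphism class depends only on the $\tW$-orbit of the cluster.

\subsection{The recognition results}

\begin{proposition}\label{prop:lines}
Suppose that $\dim N_p=1$ for $p\in\Pi$, and that $\langle\delta_p,\delta_{p+\alpha_i}\rangle\neq0$ for some pair $p,p+\alpha_i\in\Pi$. After twisting by the character $\sigma_i\mapsto-1$ if necessary, there are generators $n_p\in N_p$, unique up to a common scalar, with
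\begin{equation}\label{eq:hecke}
\sigma_in_p=n_{s_ip}\ \text{ if }(p,\alpha_i)\le0,\qquad
\sigma_in_p=2n_p-n_{s_ip}\ \text{ if }(p,\alpha_i)=1.
\end{equation}
The lines $z^kV_\mu\subset V[z^{\pm1}]$, for $\mu+k\in\Pi$, also have such generators.
\end{proposition}

\begin{proof}
On a singleton $\sigma_i$ acts by a sign. All singletons in $\Pi$ are conjugate, so after twisting this sign is $+1$.

Define an involution $s_i'$ of $\bigoplus_{p\in\Pi}N_p$ that agrees with $\sigma_i$ on $N_p$ whenever $(p,\alpha_i)\le0$. Take an orbit of $\langle s_i,s_j\rangle$ in $\Pi$, and apply the positive lifts of the elements of $\langle s_i,s_j\rangle$ to a vector in its lowest line. This gives a basis permuted by $s_i'$ and $s_j'$. So the $s_i'$ define a monomial representation of $\tW$, in which every reflection fixing $p$ acts trivially on $N_p$. Stabilizers are generated by reflections, so this is the permutation representation. The first formula and the uniqueness follow.

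For $(p,\alpha_i)=1$, rule (R) gives $\sigma_in_p=c\,n_p+c'n_{s_ip}$ with $c\ne0$ and $c'=\pm1$, and the constants do not depend on $(p,i)$. Apply a braid relation of length three to the highest vector of an orbit of size three. Comparing the coefficients of that vector gives $c=c^2+cc'$. Hence $c'=-1$ and $c=2$.

The same normalization applies to $V[z^{\pm1}]$, since $b$ is unipotent and maps the lowest line of any irreducible $\SL_2$-module onto the highest.
\end{proof}

The sign character is trivial on $\pi_1(T^\circ)$, because translations have even length. If $E$ is also equivariant under $x\mapsto x+m$, then by uniqueness this translation sends $n_p$ to $\pm n_{p+m}$, with a sign independent of $p$. Likewise $z\,n_p=\pm n_{p+1}$ in $V[z^{\pm1}]$.

For the rest of this subsection let $G=E_8$. Fix $k\in\ZZ$, and abbreviate $n_{k+\beta}$ to $n_\beta$ and $\delta_{k+\beta}$ to $\delta_\beta$. By (R),
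\[
\sigma_in_{\alpha_i}=c_1n_{\alpha_i}+h_i+c_2n_{-\alpha_i},\qquad h_i\in N_k,\quad c_2=\pm1,
\]
with $c_1,c_2$ independent of $i$. For adjacent $i,j$, the braid relation applied to $n_{\alpha_j}$ reads, by \eqref{eq:hecke},
\begin{equation}\label{eq:six}
\sigma_j\sigma_ih_j=(4-2c_1)\,n_{\alpha_i+\alpha_j}-(2+2c_2)\,n_{\alpha_j}-h_i.
\end{equation}
If $\Pi^+=\Pi$, all $h_i$ vanish, so $c_1=2$ and $c_2=-1$. In that case $(\sigma_i-1)^2=0$ on $N$.

\begin{proposition}\label{prop:adjoint}
Let $E$ be an alternating Lefschetz system with singular set $\Pi\cup\ZZ$ that satisfies the hypotheses of Proposition~\ref{prop:lines}. Suppose that for all $k\in\ZZ$:
\begin{enumerate}
\item[(a)] $(T_k-1)^2=0$, and for every $i$ the vectors $(T_k-1)\delta_{\pm\alpha_i}$ span the same nonisotropic line in $N_k$;
\item[(b)] for adjacent $i,j$, the vectors $(T_k-1)\delta_\beta$, where $\beta$ runs over the six roots spanned by $\alpha_i$ and $\alpha_j$, span a nondegenerate subspace of $N_k$ of dimension at most three.
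\end{enumerate}
Then the $\cA$-submodule $N^\flat$ generated by the $n_p$ is a sum of subspaces of the summands of $N$, and $n_p\mapsto n_p$ extends to a surjection of $\cA$-modules $N^\flat\to\fg[z^{\pm1}]$.
\end{proposition}

\begin{proof}
The form on $N_k$ is symmetric. By (R), $h_i$ spans the line in (a). Transport takes $(T_k-1)\delta_{-\alpha_i}$ to a multiple of $(T_k-1)\delta_{\alpha_i}$, so $\bar\sigma_ih_i=c_4h_i$ with $c_4=\pm1$. For $g\in N_k$, rule (R) gives
\[
\sigma_ig=\bar\sigma_ig+b_i(g)\,n_{\alpha_i},\qquad b_i(g)=c_3\,\frac{(g,h_i)}{(h_i,h_i)},\qquad c_3\ne0.
\]

We first determine the constants. The form $\langle\partial\cdot,\partial\cdot\rangle$ is invariant under $\sigma_i$. Let $P_1,P_2,P_3$ be its values on the pairs $(n_{-\alpha_i},n_{\alpha_i})$, $(n_{\alpha_i},h_i)$, $(n_{-\alpha_i},h_i)$. Then $P_2\ne0$ by (a), and invariance gives
\[
P_2=(1+c_2)P_1,\qquad P_3=c_4P_2,\qquad P_2=c_2c_4P_3+c_2c_3P_1-c_3P_2+c_1c_4P_2.
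\]
Hence $c_2=1$ and $c_3=2c_1c_4$. Let $i,j$ be adjacent and put $h=\bar\sigma_ih_j$. The three components of \eqref{eq:six} are
\[
b_i(h_j)=4-2c_1,\qquad b_j(h)=-4,\qquad \bar\sigma_jh=-h_i.
\]
Since $b_j\circ\bar\sigma_j=c_4b_j$, we get $4=c_4b_j(h_i)=c_4(4-2c_1)$. As $c_1\neq0$, this forces
\[
c_4=-1,\qquad c_1=4,\qquad c_3=-8.
\]

The vectors $h_i,h_j,h$ have the same norm, which we scale to $1$. The values of $b_i$ and $b_j$ then give
\[
(h_i,h_j)=\tfrac12,\qquad(h,h_j)=\tfrac12,\qquad(h,h_i)=-\tfrac12.
\]
So their Gram matrix has rank two, with null vector $h-h_j+h_i$. The subspace in (b) does not depend on the choice of paths near the seven points involved. It is therefore stable under $\bar\sigma_i$ and contains all three vectors. By (b) they are linearly dependent, so $h=h_j-h_i$.

If $i\ne j$ are not adjacent, then $\sigma_i$ commutes with $\sigma_j$ and fixes $n_{\pm\alpha_j}$, so it fixes $h_j$. Altogether
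\begin{equation}\label{eq:cartan}
\sigma_in_{\alpha_i}=4n_{\alpha_i}+h_i+n_{-\alpha_i},\qquad
\sigma_ih_j=h_j-|(\alpha_i,\alpha_j)|\,(h_i+4n_{\alpha_i}).
\end{equation}
Thus $N^\flat$ is spanned by the $n_p$ and by the $h_i$ for the various $k$.

In $\fg[z^{\pm1}]$, the operator $\sigma_i$ sends the Chevalley generators $f_i$ and $e_i$ to $-e_i$ and $4e_i-2\alpha_i^\vee-f_i$. It sends $g\in\ft$ to $s_ig+2\alpha_i(g)e_i$. With \eqref{eq:six} this gives \eqref{eq:cartan} again, where now $h_i$ is a nonzero multiple of $z^k\alpha_i^\vee$. A linear relation among the $h_j\in N_k$ is killed by all $b_i$. The same combination in $z^k\ft$ is then killed by all simple roots, so it is zero. Hence the map is well defined, and it is equivariant and surjective.
\end{proof}

We will also need a way to pass from relative to absolute homology. Let $L$ be a punctured line, varying in a family, and let $\epsilon$ be a small circle around the puncture $\infty$.

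\begin{lemma}\label{lem:exact}
The functor $F\mapsto H_1(L,\epsilon;F)$ is exact. As a local system on the base, each of its composition factors occurs in $H_1(L;F)$.
\end{lemma}

\begin{proof}
The other relative homology groups vanish. The groups $H_1(\epsilon;F)$ and $H_0(\epsilon;F)$ are the kernel and cokernel of one endomorphism, so they have the same class in the Grothendieck group. Hence $[H_1(L,\epsilon;F)]=[H_1(L;F)]-[H_0(L;F)]$.
\end{proof}

\section{Two quadrics on the cone of highest weight vectors}

\subsection{Main results}

Let $n$ be even and $z^n=1$. The purpose of this section is to prove the following two statements.

\begin{theorem}\label{thm:min}
For $G=D_4,E_6,E_7$ the groups $H_d(Z_t,\CC)$ form a local system on $T^\circ$, which admits a nonzero morphism to $\VV_z$.
\end{theorem}

\begin{theorem}\label{thm:e8}
For $G=E_8$, over the open subset of $T^\circ$ where the values $t^\beta$ of the roots are distinct, every composition factor of $\VV_z$ occurs in $H_{60}(Z_t,\CC)$.
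\end{theorem}

\subsection{The critical points}\label{sec:crit}

Let $g\mapsto g^{\mathsf t}$ be the Chevalley anti-involution, so that $(gv,v')=(v,g^{\mathsf t}v')$. The form $q$ is positive definite on the split real form of $V$. The group $K=\{g:g^{\mathsf t}=g^{-1}\}$ preserves $q$. It contains $M=T[2]$ and representatives of all elements of $W$. If $t=a^2$, then $q_t(v)=q(av)$ is preserved by $K_t=a^{-1}Ka$.

Put $\Sigma=\{v\in C:q(v)=1\}$, a smooth affine variety whose dimension we call $d_0$. Since $\lambda$ is a fundamental weight, $C$ has a $G$-invariant volume form. Its residue is a $K$-invariant volume form $\Omega$ on $\Sigma$, defined over $\RR$. For $y\in\ft^\circ$ and $t=\ee(y)$ consider
\[
\cX_y=\{(v,x)\in\Sigma\times\CC:\ q_t(v)=\ee(x)\}
\]
with the function $x$ and the deck transformation $\tau\colon x\mapsto x+1$.

We call such a family of functions \emph{tame} if it has the following property, locally in $y$. Outside arbitrarily small neighbourhoods of the critical points, each constant vector field on $\ft\times\CC$ lifts to a smooth vector field along which a proper function has bounded derivative. The flows of such lifts do not escape to infinity. So Ehresmann's theorem and Picard--Lefschetz theory apply as they do for a proper map.

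\begin{lemma}\label{lem:tame}
The family $x\colon\cX_y\to\CC$ is tame. Its critical points are nondegenerate, and they are the points $(\pm v_\mu,p(y))$, where $p=\mu+k\in\Pi$ and $v_\mu$ is a unit vector of weight $\mu$.
\end{lemma}

\begin{proof}
We claim that $\fk v+\fk_tv=T_vC$ unless the line $[v]$ is fixed by $T$. A nonzero covector at $v$ that kills both spaces defines a nonzero $\gamma\in\fg^*\simeq\fg$ orthogonal to $\fk$ and $\fk_t$. Then $\gamma$ and $\Ad(a)\gamma$ are fixed by transposition, so $\Ad(t)\gamma=\gamma$. As $t$ is regular, $\gamma$ lies in the Lie algebra of $T$.

On the other hand, $\gamma$ is orthogonal to the Lie algebra of the stabilizer of $v$. If we move $v$ to the highest weight vector, this says $\gamma\in\CC\lambda\oplus\mathfrak n$, where $\mathfrak n$ is the nilradical of the parabolic stabilizing $[v]$. Being semisimple, $\gamma$ is conjugate within this parabolic to a nonzero multiple of $\lambda$. So its centralizer, which contains $T$, fixes $[v]$. This proves the claim.

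Now let $(\dot y,\dot x)$ be a constant vector field. Away from the fixed lines, choose $A\in\fk$ and $A'\in\fk_t$ with
\[
Av+\pi i(\dot y-\dot x)v=A'v.
\]
The velocity $\dot v=Av$ preserves both equations of $\cX_y$. We may take $A$ to be a smooth function of $y$ and $[v]$, and it is bounded since $\mathbb P(C)$ is compact. So $\log|v|$ has bounded derivative, which proves tameness.

Finally, on $\Sigma$ we have $q_t(v)-t^\mu=\sum_{\mu'}(t^{\mu'}-t^\mu)q(v_{\mu'})$, where $v_{\mu'}$ now denotes the weight component of $v$. The tangent space at $v_\mu$ is the orthogonal sum of the real lines $\fg_{-\alpha}v_\mu$ with $(\mu,\alpha)>0$. Since $t^\alpha\ne1$, the Hessian is nondegenerate.
\end{proof}

The group $M$ exchanges the two critical points over $p(y)$. The stabilizer of either preserves $\Omega$, hence the orientation of its thimble. Therefore
\[
N=H_{d_0}(\cX_y,\{\operatorname{Im}x\ll0\};\CC)^M
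\]
has a basis with one element for each $p\in\Pi$. Let $E$ be the span of the corresponding vanishing cycles $\delta_p$ in the homology of the fibres of $x$, modulo the radical of the intersection form. It is $\tW$-equivariant through $K$. It satisfies \eqref{eq:nonint}, because colliding critical values come from distinct critical points. So $E$ is a Lefschetz system with singular set $\Pi$.

\begin{lemma}\label{lem:real}
The system $E$ satisfies the hypotheses of Proposition~\ref{prop:lines}, and its thimble module is $N$. There is a nonzero vector $r_0$ in the span of the $n_\mu$, $\mu\in W\lambda$, which is represented by a compact cycle and is fixed by $\sigma_1,\dots,\sigma_r$. No twist is needed in Proposition~\ref{prop:lines}, and $(\sigma_i-1)^2=0$ on $N$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the simple root with $(\lambda,\alpha)=1$, and put $\lambda'=\lambda-\alpha$. Take $t$ real, positive and dominant, close to the wall of $\alpha$. The two largest critical values of $q_t$ on the compact manifold $\Sigma(\RR)$ are $t^\lambda>t^{\lambda'}$.

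Consider a level slightly above $t^{\lambda'}$. Its real locus consists of the two vanishing spheres of the maxima $\pm v_\lambda$, and represents $\delta_\lambda$. In real Morse coordinates at $v_{\lambda'}$ we have $q_t-t^{\lambda'}=x_1^2-x_2^2-\dots-x_{d_0}^2$. So the vanishing sphere of $v_{\lambda'}$ meets the real locus transversally in two points. An element of $M$ on which $\lambda=-1$ and $\lambda'=1$ exchanges these points and preserves both oriented cycles. The intersection number is therefore $\pm2$. Hence $\langle\delta_\lambda,\delta_{\lambda'}\rangle\ne0$. In particular all $\delta_p$ are nonzero in $E$, and $N$ is the thimble module of $E$.

For $y$ near $0$, the manifold $\Sigma(\RR)$, oriented by $\Omega$, lifts to a cycle in $\cX_y$ on which $x$ is near $0$. Its class $r_0$ lies in the stated span and is fixed by $\sigma_1,\dots,\sigma_r$. If $r_0$ were zero, the cycle would be homologous to one in a fibre of $x$. A fibre is affine of dimension $d_0-1$, so this contradicts $\int_{\Sigma(\RR)}\Omega\ne0$.

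By \eqref{eq:hecke} and \eqref{eq:six} we have $(\sigma_i-1)^2=0$ after the twist. The existence of $r_0$ shows that the twist is trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:min}}

Here $V$ is minuscule, so Proposition~\ref{prop:lines} identifies $N$ with the loop module of $V$. Under this identification $\tau$ is the loop variable up to sign. Thus $N/(\tau-c)N\simeq\VV_z$ for one of $c=\pm z$, and $c^n=1$. We have $Z_t=\cX_y/\tau^n$, and these varieties form a locally trivial family by Lemma~\ref{lem:tame}. The natural map
\[
H_d(Z_t,\CC)\longrightarrow H_d(Z_t,\CC)^M\longrightarrow N/(\tau^n-1)N\longrightarrow N/(\tau-c)N
\]
sends the class of $\Sigma(\RR)$ to the image of $r_0$, which is nonzero.\qed

\subsection{The Seifert form in type $E_8$}

For the rest of this section $G=E_8$, so $d_0=57$ and the fibres of $x$ have even dimension. Let $S$ be the Seifert form on $N$; see \cite[Ch.~2]{AGV}. Thus $S(a,a')$ is the intersection number of $a$ with $a'$, after the boundary of $a'$ has been moved far to the left. It is invariant under $\cA$ and $\tau$. After scaling $S$ and the intersection form, we have
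\begin{equation}\label{eq:seifert}
S(n_p,n_p)=1,\qquad S(n_p,n_{p'})=0\ \text{ for }p>p',\qquad\langle\partial a,\partial a'\rangle=S(a,a')+S(a',a).
\end{equation}
Put
\[
\bS(a,a')=\sum_kS(a,\tau^ka')\,\tau^k\in\CC((\tau)).
\]
This pairing is linear over $\CC[\tau^{\pm1}]$ in $a$, and antilinear in $a'$ for $\tau\mapsto\tau^{-1}$. We extend it to $N\otimes\CC(\tau)$. For adjacent $i,j$ put
\[
D=1-\sigma_i-\sigma_j+\sigma_i\sigma_j+\sigma_j\sigma_i-\sigma_i\sigma_j\sigma_i.
\]
Since $\sigma_i^{-1}=2-\sigma_i$ on $N$, the operator $D$ is unchanged by multiplication by $\sigma_i$ or $\sigma_j$ on either side, and its adjoint is $-D$. It kills $n_p$ unless $p$ lies in an orbit of $\langle s_i,s_j\rangle$ of size six. Those orbits have lowest elements $k-\alpha_i-\alpha_j$.

\begin{lemma}\label{lem:gamma}
There are adjacent $i,j\ge1$ and a sign $\varepsilon$ such that, for $m=n_{-\alpha_i-\alpha_j}$,
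\[
\bS(Dm,m)\;\in\;\CC^\times\cdot\Bigl(\frac{1+\varepsilon\tau}{1-\varepsilon\tau}\Bigr)^2.
\]
\end{lemma}

\begin{proof}
We follow the usual Gindikin--Karpelevich computation. Write $\doteq$ for equality up to $\CC^\times$. Put $Y^\nu=(-1)^{\hgt\nu}X^\nu$ and $\gamma(u)=(u+1)/(u-1)$.

By \eqref{eq:hecke} and the description of $X^\nu$ for dominant $\nu$, the vector $f_0=n_{-\theta}$ satisfies $X^\nu f_0=u_0^{(\theta,\nu)}f_0$ for some $u_0\in\{\pm\tau^{\pm1}\}$. Suppose that $f$ is an eigenvector of the $Y^\nu$ with character $\chi$, and that $\chi(\alpha_i)\ne1$. Then \eqref{eq:bern} shows that
\[
f'=\sigma_if-(1+\gamma)f,\qquad\gamma=\gamma(\chi(\alpha_i)),
\]
is an eigenvector with character $s_i\chi$. Starting from $f_0$ we obtain an eigenbasis indexed by the roots, unitriangular with respect to the $n_\beta$ for the Bruhat order. The characters are distinct and are inverted by $\tau\mapsto\tau^{-1}$. So this basis is orthogonal for $\bS$. As $\gamma(u^{-1})=-\gamma(u)$, the invariance of $\bS$ gives
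\begin{equation}\label{eq:step}
\bS(f',f')=\gamma^2\,\bS(f,f),\qquad\bS(a,f')=\gamma\,\bS(a,f)\ \text{ if }\sigma_ia=a.
\end{equation}

Choose an increasing chain $-\theta=\beta_0,\beta_1,\dots,\beta_{57}=\theta$ with $\beta_l=s_{i_l}\beta_{l-1}$, and let $f_l$ be the corresponding eigenvectors. The roots $a_l=s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l}$ run through the $57$ roots with $(\theta,a)>0$. The factor at step $l$ is
\[
\gamma_l=\gamma\bigl((-1)^{\hgt a_l}u_0^{(\theta,a_l)}\bigr).
\]
The $56$ roots with $(\theta,a)=1$ are permuted by $a\mapsto\theta-a$, and $\hgt\theta=29$. Comparing the exponents of $E_8$ and $E_7$, their numbers in heights $1,\dots,14$ are
\[
1,1,1,1,1,2,2,2,2,3,3,3,3,3.
\]
We may arrange that $a_1,\dots,a_{28}$ are these $28$ roots in order of height. Indeed, cross the root hyperplanes along a small perturbation of the line $\hgt-c\,(\theta,\cdot)$, $0\le c\le14.25$. Then $\beta_{28}=-\alpha_i$ and $\beta_{27}=-\alpha_i-\alpha_j$ for some adjacent $i,j$. Continue with $\beta_{29}=\alpha_i$ and $\beta_{30}=\alpha_i+\alpha_j$. Then $a_{29}=\theta$ and $a_{30}=\theta-a_{28}$, so $a_{31},\dots,a_{57}$ are the roots $\theta-a_l$ with $l\le27$, in some order.

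The displayed numbers give $\sum_{l\le27}(-1)^{\hgt a_l}=1$. Since $\gamma(-u)=\gamma(u)^{-1}$, we find
\[
\gamma_1\cdots\gamma_{27}=\gamma(u_0),\qquad\gamma_{31}\cdots\gamma_{57}=\gamma(u_0)^{-1}.
\]

Put $\Gamma_l=\gamma_1\cdots\gamma_l$. By invariance, all coefficients of $r_0$ in the basis $n_\beta$ are nonzero constants. Since $\partial r_0=0$, formula \eqref{eq:seifert} for $y$ near $0$ gives $\bS(r_0,f_0)\doteq1$. Also $\bS(r_0,f_{57})\doteq\bS(f_{57},f_{57})$ by triangularity. So \eqref{eq:step} yields $\bS(f_0,f_0)\doteq\Gamma_{57}^{-1}$.

Similarly, $Dm$ is fixed by $\sigma_i$ and $\sigma_j$ and has leading term $-f_{30}$. Moreover $D$ kills $f_{27}-m$. Hence
\[
\bS(Dm,m)=\bS(Dm,f_{27})\doteq\frac{\bS(f_{30},f_{30})}{\gamma_{28}\gamma_{29}\gamma_{30}}\doteq\frac{\Gamma_{27}\Gamma_{30}}{\Gamma_{57}}=\gamma(u_0)^2.\qedhere
\]
\end{proof}

\subsection{Two more variables}

With $\varepsilon$ as in Lemma~\ref{lem:gamma}, replace $\cX_y$ by
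\[
\cX'_y=\{(v,\xi_1,\xi_2,x)\in\Sigma\times\CC^3:\ \xi_1^2,\xi_2^2\ne1,\ \ q_t(v)(1-\xi_1^2)^\varepsilon(1-\xi_2^2)^\varepsilon=\ee(x)\}.
\]
The function $x$ is now the sum of the previous one and two copies of $\frac{\varepsilon}{2\pi i}\log(1-\xi^2)$. The latter comes from a double cover of $\CC^\times$ with one critical point $\xi=0$. The sum is tame: outside its critical points, move a summand that is not critical, and glue the lifts by a partition of unity.

The thimbles of the sum are products of thimbles, and their intersection numbers multiply. So $N$ is unchanged as an $\cA$-module, and $\bS$ is multiplied by the square of the series for $\xi$. The vanishing cycle $[\xi]-[-\xi]$ has monodromy $-\varepsilon$ at infinity, so that series is
\[
1+2\sum_{k>0}(-\varepsilon\tau)^k=\frac{1-\varepsilon\tau}{1+\varepsilon\tau}.
\]
Thus for the new Seifert form $S'$ the series $\bS'(Dm,m)$ is a constant. Let $E'$ be the Lefschetz system spanned by the new vanishing cycles, modulo the radical. It is symmetric, and its local monodromies are reflections.

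\begin{lemma}\label{lem:six}
For all adjacent $i,j\ge0$ and all $k\in\ZZ$, the six cycles $\delta_{k+\beta}$, where $\beta$ runs over the roots spanned by $\alpha_i$ and $\alpha_j$, span a nondegenerate subspace of $E'$.
\end{lemma}

\begin{proof}
We first show that $\partial D=0$. All pairs of adjacent generators are conjugate in $\cA$, so we may use the pair in Lemma~\ref{lem:gamma}. Since $D$ is skew-adjoint, $\partial Dm$ is orthogonal to the cycles killed by $D$. For the other cycles it suffices, by invariance, to note that
\[
\langle\partial Dm,\partial\tau^km\rangle=S'(Dm,\tau^km)-S'(Dm,\tau^{-k}m)=0.
\]
So $\partial Dm=0$. The translates $\tau^kDm$ span the image of $D$.

Now let $m$ be the lowest of the six thimbles in the statement, and scale the form so that $\partial m$ has norm $1$. The cycles $\partial\sigma_im$ and $\partial\sigma_jm$ are orthogonal, because $k-\alpha_i$ and $k-\alpha_j$ collide inside the alcove. Invariance and $\sigma_i^{-1}=2-\sigma_i$ then determine the Gram matrix of $m,\sigma_im,\sigma_jm,\sigma_j\sigma_im,\sigma_i\sigma_jm,\sigma_i\sigma_j\sigma_im$:
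\[
\begin{pmatrix}
1&1&1&2&2&3\\1&1&0&1&1&2\\1&0&1&1&1&2\\2&1&1&1&0&1\\2&1&1&0&1&1\\3&2&2&1&1&1
\end{pmatrix}.
\]
It has rank five, and its kernel is spanned by $Dm$. As $\partial Dm=0$, the lemma follows.
\end{proof}

\subsection{The involution}

Let $M'$ be generated by $M$ and by the changes of an even number of signs in $(v,\xi_1,\xi_2)$. The form $\Omega$ has odd degree, since it comes from the $29$th power of the Kirillov form on $C$. So each single sign change acts by $-1$ on our thimbles, and $E'$ consists of $M'$-invariant classes.

Let $\dot w\in K$ represent $-1\in W$, and put $a=\ee(y/2)$. Given a point of $\cX_y'$, choose $\eta_1,\eta_2$ with $\eta_j^2=1-\xi_j^2$. Put $\eta_0=\ee(x/2)(\eta_1\eta_2)^{-\varepsilon}$, so that $\eta_0^2=q_t(v)$, and define
\[
\iota(v,\xi_1,\xi_2,x)=\bigl(\dot wav/\eta_0,\ i\xi_1/\eta_1,\ i\xi_2/\eta_2,\ -x\bigr).
\]
Since $a\dot wa=\dot w$, this map inverts $q_t(v)$, and it also inverts the $1-\xi_j^2$. Modulo $M'$ it is a well defined involution of $\cX'_y$ commuting with $\tW$. It therefore gives an isometric involution of $E'$ covering $x\mapsto-x$. Replacing $x$ by $x+1$ changes the sign of $\eta_0$, so $\iota\tau=-\tau^{-1}\iota$ on $E'$.

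For $y$ near the wall $\alpha_i=0$, move $\delta=\delta_{\alpha_i}$ along the short segment to $x=0$. Choose $\iota_0=\pm\iota$ so that
\begin{equation}\label{eq:sign}
\langle\delta,\iota_0\delta\rangle\ne\langle\delta,\delta\rangle.
\end{equation}
By equivariance one sign works for all $i$. Put $\iota_1=\tau\iota_0\tau^{-1}$, so that $\iota_1\iota_0=-\tau^2$. The group generated by $\iota_0$ and $\iota_1$ makes $E'$ descend to a local system $\bar E$ on the line with coordinate
\[
w=\ee(x/2)+\ee(-x/2).
\]
Its monodromies are $\iota_0$ and $\iota_1$ at $w=2$ and $w=-2$, and reflections at the images of the points $p(y)$. For general $y$ it is irreducible, since the vanishing cycles span $E'$ and their intersection graph is connected.

We now apply the middle convolution $\mathrm{MC}_{-1}$. Its fibre at $w$ is the parabolic homology of the $w'$-line with coefficients in $\bar E\otimes(w-w')^{1/2}$. We need the following facts; see \cite[Th.~1.1, \S2.1, Th.~2.4]{DR07} and \cite[Lemma~4.1]{DR00}. Suppose that the input is irreducible of rank greater than one, with standard monodromy generators $A_l$, and let $B_l$ be those of the output.
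\begin{itemize}
\item There are isomorphisms $\im(B_l-1)\simeq\im(A_l-1)$ under which $B_l$ acts as $-A_l$.
\item For $l'\ne l$, the map $B_{l'}-1$ on $\im(B_l-1)$ corresponds to $\pm(A_{l'}-1)$.
\item The intersection pairing turns a symmetric form on the input into an alternating form on the output.
\end{itemize}
Let $E''$ be the pullback of $\mathrm{MC}_{-1}(\bar E)$ to the $x$-line.

\begin{lemma}\label{lem:mc}
The system $E''$ is an alternating Lefschetz system with singular set $\Pi\cup\ZZ$, equivariant under $x\mapsto x+2$. It satisfies the hypotheses of Proposition~\ref{prop:adjoint}.
\end{lemma}

\begin{proof}
A collision on the $w$-line away from the mirrors is the image of a collision in $\Pi$, so $\bar E$ satisfies \eqref{eq:nonint} there. The convolution is a quotient of a thimble module, so it extends across these collisions. By the facts above it satisfies \eqref{eq:nonint}, its spaces $N_p$ are lines for $p\in\Pi$, and $\langle\delta_p,\delta_{p+\alpha_i}\rangle\ne0$.

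Fix $k\in\ZZ$. Let $\iota_k$ and $B$ be the monodromies at the image of $k$ before and after convolution. Since $\iota_k$ acts by $-1$ on $\im(\iota_k-1)$, we have $(B-1)^2=0$. Hence $T_k=B^2$ satisfies $T_k-1=2(B-1)$.

The cycles $\delta_{k-\alpha_i}$ and $\delta_{k+\alpha_i}$ differ by $B^{\pm1}$ up to a scalar, so $T_k-1$ maps them to the same line. This line is nonisotropic if and only if $(T_{k+\alpha_i}-1)(B-1)\delta_{k+\alpha_i}\ne0$. That condition is preserved by convolution, and before convolution it is \eqref{eq:sign}. This proves (a).

The subspace in (b) is spanned by the three vectors $(B-1)\delta_{k+\beta}$ with $\beta\in\{\alpha_i,\alpha_j,\alpha_i+\alpha_j\}$. It is nondegenerate if and only if none of its nonzero vectors is killed by all three operators $T_{k+\beta}-1$. This condition too is preserved by convolution. Before convolution, the subspace is the $(-1)$-eigenspace of $\iota_k$ on the span of the six cycles in Lemma~\ref{lem:six}. That eigenspace is nondegenerate, so the condition holds.
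\end{proof}

\subsection{Proof of Theorem~\ref{thm:e8}}

Let $N''$ be the thimble module of $E''$, and let $\tau^2$ denote the action of $x\mapsto x+2$ on it. The surjection from $N^\flat\subset N''$ onto the loop algebra in Proposition~\ref{prop:adjoint} takes $\tau^2$ to the square of the loop variable, up to sign. Moreover $N^\flat$ is a direct summand of $N''$ as a $\CC[\tau^{\pm2}]$-module. So over $T^\circ$ the local system $\VV_z$ is a subquotient of $N''/(\tau^2-c)N''$ for one of $c=\pm z^2$. The latter is a quotient of $H_1(L,\epsilon;E''\otimes\mathcal L)$. Here $L$ is the line with coordinate $\ee(x/2)$, punctured at $0$ and at the singular points, and $\mathcal L$ is a rank one local system that becomes trivial under $\ee(x/2)=\zeta^n$.

Now project the variety \eqref{eq:Z8} first to $(s,\xi_3,\zeta)$ and then to $\zeta$. The inequalities in its definition make these maps locally trivial, also as $t$ varies in the stated open set. A fibre $F$ of the first map is affine of dimension $58$. It is a finite \'etale cover of the fibre of $\cX_y'$ at $\ee(x)=s^4$. The covering map sends $(\xi_j,\eta_j)$ to $\xi_j$ if $\varepsilon=1$, and to $i\xi_j/\eta_j$ if $\varepsilon=-1$. So $E'$ is a subquotient of $H_{58}(F)$.

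A fibre $F_\zeta$ of the second map is a finite \'etale cover of a punctured line with coordinate $w'=s^2+s^{-2}$. On it the local system $\bar E\otimes(w-w')^{1/2}$, with $w=\zeta^n+\zeta^{-n}$, pulls back to $E'$, because $(\iota_1\iota_0)^2=\tau^4$. The parabolic homology is a subquotient of the homology relative to $\epsilon$. By Lemma~\ref{lem:exact}, every composition factor of $E''$ therefore occurs in $H_1(F_\zeta;H_{58}(F))$. Applying the lemma once more, every composition factor of $\VV_z$ occurs in
\[
H_1\bigl(\{\zeta\};H_1(F_\zeta;H_{58}(F))\bigr).
\]
All three degrees are the top degrees for affine varieties, so this group is $H_{60}(Z_t,\CC)$.\qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Statements}

Two results remain to be proved.

\begin{theorem}\label{thm:dense}
Let $G$ be exceptional or of type $D_4$. For every $z\ne\pm1$ in $\CC^\times$, the image of $\rho_z$ is Zariski dense in $G$.
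\end{theorem}

Together with Theorems~\ref{thm:min} and~\ref{thm:e8}, this shows for simply laced $G$ that $\VV_z$ is irreducible and of geometric origin when $z\ne\pm1$ is a root of unity. It then underlies a polarizable complex variation of Hodge structures, which extends to all of $T^\circ/W$. The Hodge grading on the adjoint local system is given by a cocharacter $\mu$ of the adjoint group.

\begin{theorem}\label{thm:hodge}
Let $G=D_4,E_6,E_7,E_8$, and let $z\ne\pm1$ be a root of unity. Up to conjugacy, $\mu$ takes the values $\pm1$ on the simple roots, with opposite signs on adjacent roots. The period map is an immersion wherever all $|t^{\alpha_i}|$ are sufficiently small.
\end{theorem}

From now on we write $\sigma_i$ and $X^\nu$ also for their images under $\rho_z$. Let $A$ be the group of the $X^\nu$.

\subsection{Proof of Theorem~\ref{thm:dense}}

Let $B$ be the Borel subgroup of the negative roots, and let $P_i\supset B$ be the minimal parabolic subgroups. We have
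\[
b=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}1&0\\-2&1\end{pmatrix}.
\]
Multiply these factorizations along a reduced word for a dominant translation. This shows that $X^\nu\in B$, and that its image in $T$ is $\nu(z)^{\pm1}$ times an element of order at most two.

For every root $\alpha$ there is $\nu\in\Lambda$ with $(\alpha,\nu)=1$, and then $\alpha(X^\nu)=\pm z^{\pm1}\ne\pm1$. So the semisimple parts of $A$ lie in a maximal torus $T'\subset B$ whose Lie algebra is their full centralizer in $\fg$. Hence the unipotent parts are trivial and $A\subset T'$.

Fix $i\ge1$ and $\nu$ with $(\alpha_i,\nu)=1$, and work in the quotient $\PGL_2$ of $P_i$. There $\sigma_i$ is a nontrivial unipotent element. By \eqref{eq:bern} it commutes with $X^{\nu+s_i\nu}$, so $\alpha_i(X^{s_i\nu})=\alpha_i(X^\nu)^{-1}$. If $\sigma_i$ and $A$ lay in a common Borel subgroup of $\PGL_2$, then \eqref{eq:bern} would also give $\alpha_i(X^{s_i\nu})=\alpha_i(X^\nu)$. This is impossible as $z\ne\pm1$. Hence they generate a dense subgroup of $\PGL_2$.

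Let $H$ be the Zariski closure of the image of $\rho_z$. Then $H\cap P_i$ is transitive on $P_i/B$ for every $i$, so $H$ and $H^\circ$ are transitive on $G/B$. The stabilizer $H^\circ\cap B$ is parabolic and solvable, so $G/B$ is the flag variety of $H^\circ$. Comparing Picard numbers and dimensions gives $\dim H\ge r+2\dim G/B=\dim G$.\qed

\subsection{Proof of Theorem~\ref{thm:hodge}}

Distinct roots of $T'$ have distinct restrictions to $A$. Indeed, suppose that a weight $\kappa$ is trivial on $A$. Then $\kappa$ is divisible by the order $e\ge2$ of $z^2$. If $e=2$, write $\kappa=2\kappa'$. Then $\kappa(X^\nu)=z^{\pm2(\kappa',\nu)}$, so $\kappa'$ is divisible by $2$. In either case a nonzero $\kappa$ has norm at least $9$, whereas a difference of roots has norm at most $8$.

Multiplying $t$ by a central element only rescales $q_t$. By the identification in the proof of Theorem~\ref{thm:min}, the adjoint local system therefore descends to the adjoint torus modulo $W$; for $E_8$ there is nothing to check. We obtain elements $X^{\omega_i}$ for the fundamental coweights. They preserve the root spaces of $T'$, so they lie in its adjoint torus. We add them to $A$, which remains finite.

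Embed the adjoint torus in $\CC^r$ by $t_i=t^{\alpha_i}$. The loops around the coordinate hyperplanes are the $X^{\omega_i}$, up to a common inversion. After extracting roots of the $t_i$, the local system extends across these hyperplanes, and so does the variation \cite[\S4]{Sch}. The Hodge cocharacter $\mu$ at the origin commutes with $A$, so it is a cocharacter of the adjoint torus of $T'$.

\smallskip
\emph{The axes.} The monodromy along the $i$-th axis is generated by the $A$-conjugates of $\sigma_i^2$. Its Zariski closure $H_i$ is reductive \cite{Del} and generated by unipotent elements, hence connected and semisimple. It lies in $P_i$ and is normalized by $A$. Since the roots are distinct on $A$, it is the root subgroup $\SL_2$ of $T'$ for $\alpha_i$.

For $j\ne i$ the element $X^{\omega_j}$ commutes with $\sigma_i$, so $\alpha_i(X^{\omega_j})=1$. Thus $\alpha_i(X^\nu)=c_i^{(\alpha_i,\nu)}$ for some $c_i=\pm z^{\pm1}$. Represent the action of $X^{\omega_i}$ on $H_i$ by $X=\diag(c_i,1)$. By \eqref{eq:bern} we have $\sigma_i^{-1}X\sigma_i^{-1}=\pm\diag(1,c_i)$. The matrix $X\sigma_i^{-1}$ is not scalar but its square is, so this square is $-\det X$. The sign is therefore $-1$, and
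\begin{equation}\label{eq:ci}
X^{\alpha_i^\vee}=(X\sigma_iX^{-1})\,\sigma_i=\alpha_i^\vee(-c_i).
\end{equation}
Evaluating an adjacent simple root $\alpha_j$ gives $c_j=-c_i$.

By the theorem of the fixed part, the period map on the axis takes values in an orbit of $H_i$. It is nonconstant, since the monodromy is infinite. Griffiths transversality then gives $\mu(\alpha_i)=\pm1$, and the period map takes values in a disc.

Near $t_i=0$ it has the form $c\,t_i^{a_i}+\cdots$ with $c\ne0$ and $a_i>0$. Pull back the Poincar\'e metric to the $t_i$-line. It has cone angle $2\pi a_i$ at $0$, the same angle at $\infty$ by the symmetry $s_i$, and a cusp at $1$. Elsewhere its cone angles are at least $2\pi$. By Gauss--Bonnet its area is at most $2\pi(1-2a_i)$. Hence $0<a_i<\frac12$.

On the other hand $\ee(a_i)=c_i^{\pm\mu(\alpha_i)}$, with a sign that does not depend on $i$. So the sign of $\mu(\alpha_i)\operatorname{Im}c_i$ is independent of $i$. As $c_j=-c_i$ for adjacent nodes, the values $\mu(\alpha_i)$ alternate.

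\smallskip
\emph{The period map.} Use exponential coordinates on the flag variety near the Hodge filtration at the origin. Let $F_i$ be the component of the period map along that one of $\pm\alpha_i$ which is a tangent direction. Equivariance under $A$ shows that $F_i$ is $t_i^{a_i}$ times a holomorphic function of $(t_1,\dots,t_r)$. Restriction to the $i$-th axis shows that this function is nonzero at the origin. So the Jacobian matrix of the $\log F_i$ with respect to the $\log t_j$ tends to $\diag(a_1,\dots,a_r)$ at the origin.\qed

\subsection{Proof of the main theorem}

Statement (1) is Theorem~\ref{thm:dense}. It implies that $\VV_z$ is irreducible, also on dense open subsets of $T^\circ$. For $E_8$, statement (2) is then Theorem~\ref{thm:e8}. For $D_4$, $E_6$ and $E_7$ the morphism in Theorem~\ref{thm:min} is surjective on all of $T^\circ$. Restricting it to the maximal tori of $G_2\subset D_4$ and $F_4\subset E_6$ gives (2) in the remaining cases. Geometric origin descends from $T^\circ$ to $T^\circ/W$ by taking direct images.

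These two subtori meet the region where all $|t^{\alpha_i}|$ are small. So Theorem~\ref{thm:hodge} gives the assertion on period maps in (3) for all five groups.

To find the Hodge numbers, write $\mu=\sum\mu(\alpha_i)m_i\alpha_i^\vee$. Then $2m_i+\sum_{j\sim i}m_j=1$, where $j$ runs over the neighbours of $i$, and $(\mu,\mu)=\sum m_i$. In Bourbaki's numbering the solutions for $D_4,E_6,E_7,E_8$ are
\begin{gather*}
(1,-1,1,1),\qquad(0,1,1,-1,1,0),\\
(-1,\tfrac52,3,-4,\tfrac72,-2,\tfrac32),\qquad(-2,4,5,-7,6,-4,3,-1).
\end{gather*}
So $(\mu,\mu)=2,2,\frac72,4$. In each case the coweights of this norm form one Weyl orbit, namely that of $\theta^\vee$, $\theta^\vee$, $\omega_2$, $\omega_1$. The corresponding gradings of $V^\sharp$ have dimensions
\[
(2,4,2),\qquad(6,15,6),\qquad(7,21,21,7),\qquad(14,64,92,64,14).
\]
For $G_2$ and $F_4$ we remove a trivial summand. It has the middle type, because its complement is self-dual. This proves (3).

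The traces of $\Ad\circ\rho_z$ lie in $\QQ(z)$. They are real, since this local system is self-dual and preserves a nondegenerate Hermitian form. For the opposite inclusion in (4), take a long simple root $\alpha_i$ and $\nu\in\Lambda$ with $(\alpha_i,\nu)=1$. The unipotent elements $\sigma=\sigma_i$ and $\sigma'=X^\nu\sigma_iX^{-\nu}$ lie in the group $H_i\simeq\SL_2$, which for $G_2$ and $F_4$ we form in the simply laced overgroup. By \eqref{eq:ci}, in $\SL_2$ we have
\[
\tr(\log\sigma'\log\sigma)=-2-c_i-c_i^{-1}.
\]
The function $l\mapsto\tr\Ad(\sigma'^{\,l}\sigma^l)$ is a polynomial whose coefficient of $l^2$ is a nonzero rational multiple of this number, plus zero from the squares of the logarithms. Its values at all multiples of some integer lie in the trace field of any given subgroup of finite index. By interpolation that field contains $c_i+c_i^{-1}=\pm(z+z^{-1})$. This proves (4).\qed

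\begin{thebibliography}{BCDR95}

\bibitem[A'C79]{AC} N.~A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).

\bibitem[AGV88]{AGV} V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko, \emph{Singularities of differentiable maps, II}, Birkh\"auser, 1988.

\bibitem[BCDR95]{BCDR} P.~Bowcock, E.~Corrigan, P.~E. Dorey and R.~H. Rietdijk, \emph{Classically integrable boundary conditions for affine Toda field theories}, Nucl. Phys. B 445 (1995).

\bibitem[BCE+19]{BCE} G.~Boxer, F.~Calegari, M.~Emerton, B.~Levin, K.~Madapusi Pera and S.~Patrikis, \emph{Compatible systems of Galois representations associated to the exceptional group $E_6$}, Forum Math. Sigma 7 (2019).

\bibitem[CW02]{CW} A.~M. Cohen and D.~B. Wales, \emph{Linearity of Artin groups of finite type}, Israel J. Math. 131 (2002).

\bibitem[Del87]{Del} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

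\bibitem[DR00]{DR00} M.~Dettweiler and S.~Reiter, \emph{An algorithm of Katz and its application to the inverse Galois problem}, J. Symbolic Comput. 30 (2000).

\bibitem[DR03]{DR07} M.~Dettweiler and S.~Reiter, \emph{On the middle convolution}, arXiv:math/0305311.

\bibitem[DR10]{DR10} M.~Dettweiler and S.~Reiter, \emph{Rigid local systems and motives of type $G_2$}, Compos. Math. 146 (2010).

\bibitem[DP08]{DP} J.~Draisma and J.~in 't panhuis, \emph{Constructing simply laced Lie algebras from extremal elements}, Algebra Number Theory 2 (2008).

\bibitem[F\ae24]{Fae} J.~F\ae rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

\bibitem[Gri98]{Gri} M.~Grinberg, \emph{A generalization of Springer theory using nearby cycles}, Represent. Theory 2 (1998).

\bibitem[GLY16]{GLY} R.~Guralnick, F.~L\"ubeck and J.~Yu, \emph{Rational rigidity for $F_4(p)$}, Adv. Math. 302 (2016).

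\bibitem[HO87]{HO} G.~J. Heckman and E.~M. Opdam, \emph{Root systems and hypergeometric functions I}, Compositio Math. 64 (1987).

\bibitem[Kat96]{Katz} N.~M. Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, 1996.

\bibitem[KLM26]{KLM} T.~Kr\"amer, D.~Litt and M.~Maculan, \emph{$E_6$-local systems from cubic threefolds}, arXiv:2604.20970.

\bibitem[vdL83]{vdL} H.~van der Lek, \emph{The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.

\bibitem[Loo81]{Loo} E.~Looijenga, \emph{Rational surfaces with an anti-canonical cycle}, Ann. of Math. 114 (1981).

\bibitem[Mac03]{Mac} I.~G. Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge University Press, 2003.

\bibitem[Sch73]{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Ser94]{Ser} J.-P. Serre, \emph{Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}, in Motives, Proc. Sympos. Pure Math. 55, 1994.

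\bibitem[Yun14]{Yun14} Z.~Yun, \emph{Motives with exceptional Galois groups and the inverse Galois problem}, Invent. Math. 196 (2014).

\bibitem[Yun16]{Yun16} Z.~Yun, \emph{Epipelagic representations and rigid local systems}, Selecta Math. 22 (2016).

\end{thebibliography}

\end{document}
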